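\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cat}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\En}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}

\begin{document}

\title[Subfactors of subexponential growth]{Cyclotomic integers, harmonic cocycles, and subfactors of subexponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every irreducible subfactor of subexponential growth is a composition of finite depth subfactors and Wassermann subfactors of compact Lie groups. Its index is therefore the index of a finite depth subfactor, and in particular a cyclotomic integer. We also prove that a strongly amenable subfactor without intermediate subfactors either has finite depth or is a Wassermann subfactor. Both results come from showing that a strongly amenable subfactor of infinite depth has a nonzero harmonic cocycle with values in a symmetric object of the Drinfeld center.
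\end{abstract}

\maketitle

\section{Introduction}

By a subfactor we mean an irreducible inclusion $A<B$ of $\mathrm{II}_1$ factors of finite index. If the depth is finite, then the index is a cyclotomic integer, by a theorem of Etingof--Nikshych--Ostrik \cite[\S 8.5]{ENO}. Asaeda--Yasuda \cite{AY} and Calegari--Morrison--Snyder \cite{CMS} used this fact to exclude principal graphs and index values, and it is stressed in \cite[\S 3]{CMS} that these conclusions rest on finiteness. Some hypothesis is needed. Every real number $\ge 4$ is an index \cite{Po95}, and according to a recent preprint every real number $\ge 16$ is the index of a hyperfinite subfactor \cite{WW}. We show that finite depth can be weakened to a growth condition.

Let $v(n)$ be the sum of $d(Y)^2$ over the vertices $Y$ of depth at most $n$ in the principal graph, where $d(Y)$ is the dimension of the corresponding bimodule. The subfactor has \emph{subexponential growth} if $v(n)^{1/n}\to 1$.

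\begin{theorem}\label{thm:index}
The index of a subfactor of subexponential growth is also the index of a finite depth subfactor. In particular, it is a cyclotomic integer.
\end{theorem}

Every restriction on the indices of finite depth subfactors thus holds in this larger class. The reason is structural. Let $G\subset PU(k)$ be a closed subgroup which fixes only the scalars in $M_k(\mathbf C)$, and let $G$ act minimally on the hyperfinite factor $R$. Then $R^G<(R\ot M_k(\mathbf C))^G$ has index $k^2$ \cite{Wa}. We call any subfactor with such a standard invariant a \emph{Wassermann subfactor}.

\begin{theorem}\label{thm:chain}
If $A<B$ has subexponential growth, then there is a chain
$$A=A_0<A_1<\dots<A_m=B$$
in which each $A_i<A_{i+1}$ either has finite depth or is a Wassermann subfactor. Indeed, every maximal chain has this property.
\end{theorem}

\begin{remark}
The steps may all have finite depth when $A<B$ does not. Grigorchuk's group \cite{Gr} is generated by subgroups $H$ and $K$ of orders $2$ and $4$. The associated Bisch--Haagerup subfactor $R^H<R\rtimes K$ \cite{BH} has index $8$, and its growth is subexponential but faster than any polynomial.
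\end{remark}

Subexponential growth implies strong amenability in the sense of Popa \cite{Po94}, and both theorems follow from a statement about strongly amenable subfactors. Call $A<C$ \emph{classical} if the $C^*$-tensor category generated by ${}_AC_A$ is equivalent to the representation category of a compact group. The index of a classical subfactor is an integer.

\begin{theorem}\label{thm:main}
Let $A<B$ be strongly amenable and of infinite depth. Then there is a factor $C$ with $A\subsetneq C\subseteq B$ such that $A<C$ is classical.
\end{theorem}

\begin{corr}\label{cor:maximal}
A strongly amenable subfactor with no proper intermediate subfactor either has finite depth or is a Wassermann subfactor.
\end{corr}

We also obtain an arithmetic criterion for finite depth. It applies, for instance, whenever the index is a unit.

\begin{corr}\label{cor:unit}
If $A<B$ has subexponential growth and infinite depth, then $[B:A]/p$ is an algebraic integer for some rational prime $p$.
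\end{corr}

Here is the plan of the proof of Theorem~\ref{thm:main}. We look for an object of the Drinfeld center whose braiding with itself is a symmetry, since the Doplicher--Roberts theorem will then supply a compact group. Our starting point is a harmonic cocycle $b$ with values in a possibly infinite central object $M$. A cocycle can be evaluated on any object, including $M$ itself. The result is a harmonic operator $L$, whose gradient measures the failure of $M$ to be symmetric. Strong amenability makes the random walk on $\End(M)$ recurrent, so the best constant in a certain Hardy inequality tends to infinity. We apply this inequality to truncations of $L$, and find that its near-extremizers give negligible weight to the gradient of $L$. In the limit they define a symmetric quotient in which $b$ survives.

\begin{remark}
Several ingredients are borrowed. Infinite central objects were introduced by Neshveyev--Yamashita \cite{NY}, and cocycles with values in them come from \cite{PSV} and \cite[\S 7]{KRVV}. For groups, harmonic cocycles were constructed by Mok \cite{Mok}, Korevaar--Schoen \cite{KS} and Shalom \cite{Sh}. They drive the proofs of Gromov's theorem by Kleiner \cite{Kl} and Ozawa \cite{Oz}. Those proofs reduce to finite-dimensional representations, which is not possible for intermediate growth. Our use of entropy follows \cite{EK,BDKY}, and the link between zero entropy and recurrence is modelled on the lamplighter groups of \cite{KV}. Growth of subfactors and quantum groups is studied in \cite{Po94,HI,BV,DPR}. The new step is the estimate of \S\ref{sec:estimates}.
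\end{remark}

\begin{remark}
We do not prove Theorem~\ref{thm:index} for all amenable subfactors, or even for all strongly amenable ones. The argument needs zero entropy at each step of the chain, and we can show that this is inherited only under the growth hypothesis.
\end{remark}

\subsection{Detailed summary}
Notation is fixed in \S\ref{sec:prelim}. In \S\ref{sec:background} we recall the entropy of a subfactor and deduce all the other results from Theorem~\ref{thm:main}. In \S\ref{sec:cocycles} we construct the cocycle and prove recurrence (Theorem~\ref{thm:recurrence}). The main estimate is Theorem~\ref{thm:estimate}. In \S\ref{sec:final} we pass to the limit and complete the proof of Theorem~\ref{thm:main}.

\section{Definitions and preliminaries}\label{sec:prelim}

Let $X={}_AB_B$ and $\delta=d(X)=[B:A]^{1/2}$. Let $\Cat$ consist of the finite direct sums of simple bimodules, of all four types, which occur in tensor products of $X$ and $\bar X$. The product of bimodules whose types do not match is zero, and the unit is $\one={}_AA_A\oplus{}_BB_B$. We use standard duals throughout, so that diagrams are spherical, and write $\Tr$ for the categorical trace, with $\Tr(1_Y)=d(Y)$. The self-dual object
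$$S=X\oplus\bar X$$
generates $\Cat$, and both partial traces of $1_S$ equal $\delta\cdot 1_\one$.

\subsection{Central objects}
We follow \cite[\S\S 2--3]{NY}. An \emph{ind-object} is a formal sum $V=\bigoplus_U V(U)\ot U$ over simple objects $U$, where $V(U)=\Hom(U,V)$ is a Hilbert space. A morphism is a bounded family of operators between these spaces. We write $\|x\|_\infty$ for the operator norm and $\|x\|=\Tr(x^*x)^{1/2}$ for the Hilbert--Schmidt norm. We also use families which are not uniformly bounded. Identities involving them are read on one isotypic component at a time.

\begin{df}
A \emph{central object} is an ind-object $V$ together with unitaries $e^V_Y\colon Y\ot V\to V\ot Y$, natural in $Y$, such that $e^V_{Y\ot Z}=(e^V_Y\ot 1)(1\ot e^V_Z)$.
\end{df}

Here $Y$ may be any ind-object. We omit the superscript when it is clear. Direct sums and tensor products of central objects are central, and $e^V_W$ is a morphism of central objects when $W$ is central. The conjugate $\bar V$ is central, with $e^{\bar V}_Y$ the transpose of $e^V_{\bar Y}$.

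Fix a free ultrafilter $\omega$ on $\mathbf N$. For $Y\in\Cat$, each isotypic component of $e_Y$ is a finite matrix of bounded operators between the spaces $V(U)$. Hence the ultrapowers $V(U)^\omega$ form a central object $V^\omega$.

\subsection{The Markov operator}
Let $V$ and $W$ be central. For a morphism of ind-objects $x\colon V\to W$, define morphisms $V\ot S\to W\ot S$ by
$$\iota(x)=x\ot 1_S,\qquad \alpha(x)=e^W_S(1_S\ot x)(e^V_S)^*,\qquad \nabla x=\alpha(x)-\iota(x).$$
Put $E=\delta^{-1}(\id\ot\Tr_S)$ and $P=E\circ\alpha$. In the Hilbert--Schmidt norm of a morphism $V\ot S\to W\ot S$ or $S\ot V\to S\ot W$, we divide the trace by $\delta$. Then $\iota$ and $\alpha$ preserve composition, adjoints and both norms.

\begin{lemma}\label{lem:markov}
\begin{enumerate}
\item $P$ is a self-adjoint contraction on Hilbert--Schmidt morphisms, and $\|\nabla x\|^2=2\langle x,(1-P)x\rangle$. For positive $x$ and $y$ we have $\Tr(x\,Py)=\Tr(y\,Px)$ in $[0,\infty]$.
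\item Frobenius reciprocity identifies Hilbert--Schmidt morphisms $V\to W\ot M\ot W'$ with Hilbert--Schmidt morphisms $\bar W\ot V\ot\bar W'\to M$, for any four central objects. It preserves $\|x\|$ and $\|\nabla x\|$.
\item $\alpha(1_V\ot x)=1_V\ot\alpha(x)$, and $\nabla(e^V_W)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Draw $e^V_Y$ as a strand $Y$ passing under a strand $V$. Naturality with respect to the duality morphisms shows that $e_{\bar Y}$ is obtained from $e_Y^{-1}$ by bending the strand $Y$. Together with the definition of $e^{\bar V}$, this shows that a rotated crossing is again a crossing.

Suppose that $x$ and $y$ factor through objects of $\Cat$. Then $\delta\langle y,Px\rangle$ is the value of the spherical diagram in which $x$ and $y^*$ are joined along all their strands, and are separated by a loop $S$ passing under these strands. Only finite subobjects contribute to this diagram. Since $S\cong\bar S$, the description is symmetric in $x$ and $y^*$. It also does not depend on which strands are regarded as inputs. This gives (1) and (2), by density for Hilbert--Schmidt morphisms and by monotone convergence for positive ones. Part (3) follows from $e^{V\ot W}_Y=(1\ot e^W_Y)(e^V_Y\ot 1)$ and naturality.
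\end{proof}

\section{Background on subfactors}\label{sec:background}

\subsection{Growth and entropy}
The vertices of the principal graph $\Gamma$ are the simple summands of the alternating products $X\ot\bar X\ot X\ot\cdots$. Write $\Gamma_{YY'}$ for its adjacency matrix. Let $(Y_n)$ be the random walk which starts at ${}_AA_A$ and has transition probabilities
$$p(Y,Y')=\frac{\Gamma_{YY'}\,d(Y')}{\delta\, d(Y)}.$$
The law of $Y_n$ is $\mu_n(Y)=\delta^{-n}m_n(Y)d(Y)$, where $m_n(Y)$ counts the paths of length $n$ from ${}_AA_A$ to $Y$. Put
$$H_n=\sum_Y\mu_n(Y)\log\frac{d(Y)^2}{\mu_n(Y)}.$$
The standard invariant of $A<B$ is strongly amenable if and only if
\begin{equation}\label{eq:entropy}
H_n/n\longrightarrow 0;
\end{equation}
see \cite[\S 5.3]{Po94} and \cite{HI}. We use strong amenability only in this form, and we do not assume that $A$ is hyperfinite. Jensen's inequality gives $H_n\le\log v(n)$, so subexponential growth implies \eqref{eq:entropy}.

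\begin{lemma}\label{lem:hereditary}
If $A<B$ has subexponential growth and $A\subseteq C\subseteq D\subseteq B$, then $C<D$ has subexponential growth.
\end{lemma}

\begin{proof}
Let $Z={}_AC_C$ and $n\ge1$. An even vertex $Y$ of depth at most $2n$ for $C<D$ is a summand of $D^{\ot_C n}$. Its restriction $Z\ot Y\ot\bar Z$ to $A$ is contained in $B^{\ot_A n}$. By Frobenius reciprocity, $Y$ is a summand of $\bar Z\ot Y'\ot Z$ for some vertex $Y'$ of $\Gamma$ of depth at most $2n$. The sum of $d(Y)^2$ over all such $Y$ is therefore at most $d(Z)^4v(2n)$. The odd vertices of depth at most $2n+1$ contribute at most $[D:C]$ times as much.
\end{proof}

\subsection{Deduction of the other results from Theorem~\ref{thm:main}}

\begin{proof}[Proof of Corollary~\ref{cor:maximal}]
Suppose that the depth is infinite. By Theorem~\ref{thm:main}, $A<B$ is classical. The $Q$-system ${}_AB_A$ then corresponds to a finite-dimensional $C^*$-algebra $Q$ with an ergodic action of a compact group, and intermediate subfactors correspond to invariant unital $*$-subalgebras. The center of $Q$ is such a subalgebra. If it is all of $Q$, then the group acts through a finite permutation group and the depth is finite. Hence $Q=M_k(\mathbf C)$, and the $Q$-system is that of the Wassermann subfactor for the image of the group in $PU(k)$.
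\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:index} and~\ref{thm:chain}]
Maximal chains are finite, since a proper inclusion has index at least $2$. Each step of a maximal chain has subexponential growth by Lemma~\ref{lem:hereditary}, so Corollary~\ref{cor:maximal} applies to it. Thus $[B:A]$ is a product of integers and finite depth indices. Crossed products by finite groups realize all positive integers as finite depth indices, and tensor products show that these indices are closed under multiplication.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unit}]
Take $C$ as in Theorem~\ref{thm:main}. Then $[C:A]$ is an integer greater than $1$, and $[B:C]$ is an algebraic integer by Lemma~\ref{lem:hereditary} and Theorem~\ref{thm:index}.
\end{proof}

\begin{remark}
Every simple object $Y$ of a rigid $C^*$-tensor category generates the standard invariant of a subfactor of index $d(Y)^2$ \cite{Po95}. So in a rigid $C^*$-tensor category of subexponential growth, $d(Y)^2$ is a cyclotomic integer for every simple $Y$.
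\end{remark}

\section{Harmonic cocycles}\label{sec:cocycles}

For the rest of the paper we assume that $\Gamma$ is infinite and that \eqref{eq:entropy} holds.

\subsection{Existence}

\begin{df}
A \emph{cocycle} with values in a central object $M$ is a natural family of morphisms $b_Y\colon Y\to M\ot Y$, for $Y\in\Cat$, such that
\begin{equation}\label{eq:cocycle}
b_{Y\ot Z}=b_Y\ot 1+(e_Y\ot 1)(1\ot b_Z).
\end{equation}
It is \emph{harmonic} if $E(b_S)=0$.
\end{df}

For simple $Y$, let $\psi(Y)$ be the scalar $b_Y^*b_Y$. Naturality extends $b_V$ to all ind-objects $V$, as a possibly unbounded morphism. Put $\tilde b_V=e_V^*b_V$ and $\Psi_V=b_V^*b_V$. Then $\Psi_V$ acts by $\psi(U)$ on the $U$-isotypic component, so it commutes with all morphisms. By \eqref{eq:cocycle},
\begin{equation}\label{eq:t}
\Psi_{V\ot W}=\Psi_V\ot 1+1\ot\Psi_W+t_{V,W}+t_{V,W}^*,\qquad t_{V,W}=(\tilde b_V\ot 1)^*(1\ot b_W),
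\end{equation}
and $t_{V,W}$ is natural in both variables.

Let $R_Y\colon\one\to\bar Y\ot Y$ be the duality morphism. We have $b_\one=0$, hence $b_{\bar Y\ot Y}R_Y=0$, and hence $(\tilde b_{\bar Y}\ot 1)R_Y=-(1\ot b_Y)R_Y$. It follows that
\begin{equation}\label{eq:dual}
(\Tr_{\bar Y}\ot\id)(\tilde b_{\bar Y}\tilde b_{\bar Y}^*)=(\id\ot\Tr_Y)(b_Yb_Y^*)\quad\text{in }\End(M).
\end{equation}
In particular $\psi(\bar Y)=\psi(Y)$.

\begin{lemma}\label{lem:existence}
There is a harmonic cocycle with $\psi(X)=1$.
\end{lemma}

\begin{proof}
Let $Z=\bigoplus_{Y\in\Gamma}\bar Y\ot Y$ carry the regular half-braiding of \cite[\S 3.2]{NY}. (The unit is simple there, but the formula and its verification are the same here.) The morphisms $d(Y)^{-1/2}R_Y$ identify $\Hom(\one,Z)$ with $\ell^2(\Gamma)$, and $P$ with $\delta^{-1}$ times the adjacency matrix. For the basis vector $\xi_0$ at ${}_AA_A$, Jensen's inequality gives
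$$\|P^n\xi_0\|^2=\sum_Y\frac{\mu_n(Y)^2}{d(Y)^2}\ge e^{-H_n}.$$
So $P$ has norm $1$, and $1$ lies in its spectrum because $\Gamma$ is bipartite. It is not an eigenvalue. Indeed, if $P\xi=\xi$ then $\xi/d$ is harmonic for the random walk and tends to zero at infinity, so it vanishes by the maximum principle.

We may therefore choose $\xi_k$ in the spectral subspace for $(1-1/k,1)$ with $\langle\xi_k,(1-P)\xi_k\rangle=1$. Then $b^k_Y=e_Y(1\ot\xi_k)-\xi_k\ot 1$ is a cocycle with $b^k_S=\nabla\xi_k$. It satisfies $\psi_k(X)+\psi_k(\bar X)=\|\nabla\xi_k\|^2=2$ and
$$\|E(b^k_S)\|^2=\|(1-P)\xi_k\|^2\le 1/k.$$
By \eqref{eq:cocycle}, the sequence $(b^k_Y)_k$ is bounded for each $Y\in\Cat$. These sequences define the required cocycle, with values in $Z^\omega$.
\end{proof}

Fix such a cocycle, with values in $M$. Write $b=b_S$, so that $b^*b=1$. If $U$ and $U'$ are simple and $U'$ is a summand of $U\ot S$ or $S\ot U$, then \eqref{eq:cocycle} gives
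\begin{equation}\label{eq:lipschitz}
\bigl|\sqrt{\psi(U')}-\sqrt{\psi(U)}\bigr|\le 1.
\end{equation}

\subsection{Recurrence}
Let $\beta=E(bb^*)\in\End(M)$. Then $0\le\beta\le1$ and $\Tr\beta=2$. For $\eps>0$ put
$$\En_\eps(x)=\|\nabla x\|^2+\eps\|x\|^2,$$
$$\Lambda(\eps)=\sup\{\Tr(\beta\chi^2):\chi\in\End(M),\ \chi\ge0,\ \En_\eps(\chi)\le1\}.$$
Note that $\Lambda(\eps)\le1/\eps$. The following is our Hardy inequality.

\begin{lemma}\label{lem:hardy}
Let $V$, $W$ and $W'$ be central, and let $x\colon V\to W\ot M\ot W'$ be Hilbert--Schmidt. Then
$$\Tr\bigl(x^*(1\ot\beta\ot1)x\bigr)\le2\Lambda(\eps)\,\En_\eps(x).$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:markov}(2) we may assume that $W=W'=\one$. The left side is then $\Tr(\beta\chi^2)$ with $\chi=|x^*|$. The Araki--Yamagami inequality \cite{ArY} says that $\bigl\||y|-|z|\bigr\|\le\sqrt2\,\|y-z\|$ for Hilbert--Schmidt operators. Applied to $\alpha(x^*)$ and $\iota(x^*)$ on each isotypic component, it gives $\En_\eps(\chi)\le2\En_\eps(x)$.
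\end{proof}

\begin{theorem}\label{thm:recurrence}
$\Lambda(\eps)\to\infty$ as $\eps\to0$.
\end{theorem}

\begin{proof}
Write $V=S^{\ot n}$ and $\gamma_n=\delta^{-n}(\id\ot\Tr_V)(b_Vb_V^*)$. Harmonicity and induction give $(\id\ot\Tr_V)(b_V)=0$. So when $b_{S\ot V}$ is expanded by \eqref{eq:cocycle}, the cross terms in $\gamma_{n+1}$ vanish, and $\gamma_{n+1}=\beta+P\gamma_n$. Thus $\gamma_n=\sum_{j<n}P^j\beta$. Put $G_n=\Tr(\beta\gamma_n)$, which increases with $n$. We have
$$\|\nabla\gamma_n\|^2=2\Tr\bigl(\gamma_n(\beta-P^n\beta)\bigr)\le2G_n,\qquad G_n^2\le2\Tr(\beta\gamma_n^2),$$
the second by Cauchy--Schwarz. Hence $\lim_{\eps\to0}\Lambda(\eps)\ge G_n/4$ for all $n$, and it suffices to show that $G_n$ is unbounded.

Let $f(Y,Y')=\psi(Y')-\psi(Y)$ and $t=t_{V,S}$. Then $E(t)=0$, and by \eqref{eq:dual},
$$\delta^{-n-1}\Tr(tt^*)=\delta^{-n}\Tr\bigl(\tilde b_V^*(1\ot\beta)\tilde b_V\bigr)=G_n.$$
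The object $V\ot S$ is the sum of two alternating words. Under the normalized trace on the word beginning with $X$, the operator $\Psi_{V\ot S}-\Psi_V\ot1=1+t+t^*$ has the law of $f(Y_n,Y_{n+1})$. This random variable therefore has mean $1$ and variance at most $4G_n$.

Let $q$ be the law of $(Y_n,Y_{n+1})$ and let $q'$ be the law of $(Y_{n+2},Y_{n+1})$. Then $f$ has mean $1$ under $q$ and mean $-1$ under $q'$, and both second moments are at most $1+4G_{n+1}$. On the support of $q$,
$$\frac{q(Y,Y')}{q'(Y,Y')}=\frac{\mu_n(Y)\,d(Y')^2}{\mu_{n+1}(Y')\,d(Y)^2}.$$
Therefore $\sum(\sqrt q-\sqrt{q'})^2\le\sum q\log(q/q')=H_{n+1}-H_n$. By Cauchy--Schwarz,
$$2=\sum f\cdot(q-q')\le2\,(H_{n+1}-H_n)^{1/2}(1+4G_{n+1})^{1/2}.$$
If $G_n$ were bounded then $H_n$ would grow linearly, contrary to \eqref{eq:entropy}.
\end{proof}

\section{Estimates}\label{sec:estimates}
\setcounter{theorem}{0}

Put $L=b_M\colon M\to M\ot M$ and $\Psi=\Psi_M=L^*L$. Let $p_s$ be the projection onto the eigenspace of $\Psi$ for the eigenvalue $s$, and let $p_{\le r}=\sum_{s\le r}p_s$. These projections commute with $\End(M)$. This section is devoted to the following result.

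\begin{theorem}\label{thm:estimate}
Let $\eps_k\to0$, and let $\chi_k\in\End(M)$ be positive with $\En_{\eps_k}(\chi_k)\le1$. Then for every $r$,
$$\lim_{k\to\omega}\frac{\|\nabla L\;\iota(\chi_kp_{\le r})\|^2}{\Lambda(\eps_k)}=0.$$
\end{theorem}

\subsection{The gradient of $L$}
For central objects $V$ and $W$, let
$$J_{V,W}=e^W_V-(e^V_W)^*\colon V\ot W\to W\ot V$$
be the difference of the two crossings. It is a morphism of central objects, and $J_{V,W}^*=-J_{W,V}$.

\begin{lemma}\label{lem:gradient}
We have $\nabla L=(J_{M,M}\ot1)(1_M\ot b)$. Consequently $\|\nabla L\|_\infty\le2$, $PL=L$, and $E(\nabla L^*\,\nabla L)=P\Psi-\Psi$.
\end{lemma}

\begin{proof}
Naturality of the cocycle gives $b_{M\ot S}=(1\ot e_S)\,b_{S\ot M}\,e_S^*$. Expanding both sides by \eqref{eq:cocycle}, we find
$$\iota(L)+(e_M\ot1)(1\ot b)=(1\ot e_S)(b\ot1)e_S^*+\alpha(L).$$
Naturality of $e$ with respect to $b\colon S\to M\ot S$ shows that the first term on the right equals $(e_M^*\ot1)(1\ot b)$. This proves the formula. Since $E(b)=0$ we get $PL=L$, and the last identity follows on expanding the product.
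\end{proof}

\subsection{Drift and variance}
Fix $\eps$ with $\Lambda=\Lambda(\eps)\ge1$, write $\En=\En_\eps$, and fix $\chi\ge0$ with $\En(\chi)\le1$. Below, $c$ denotes an absolute constant which may change from line to line. Define
$$m(s,t)=\|\iota(\chi p_s)\,\alpha(p_t)\|^2,$$
$$\nu(s)=\sum_t(t-s)\,m(s,t),\qquad\kappa(s)=\sum_t(t-s)^2\,m(s,t).$$
The measure $m$ has total mass $\|\chi\|^2$. By \eqref{eq:lipschitz}, $\iota(p_s)\alpha(p_t)=0$ unless $|\sqrt s-\sqrt t|\le2$. Lemma~\ref{lem:gradient} gives
$$\nu(s)=\Tr\bigl(\chi^2p_s(P\Psi-\Psi)\bigr)=\|\nabla L\;\iota(\chi p_s)\|^2,$$
and clearly $\kappa(s)=\|\iota(\chi p_s)\nabla\Psi\|^2$. Put $N(r)=\sum_{s\le r}\nu(s)$ and $K(r)=\sum_{s\le r}\kappa(s)$. Thus $N(r)$ is the numerator in Theorem~\ref{thm:estimate}, and $N(r)\le4\|\chi\|^2$ for all $r$.

\begin{lemma}\label{lem:symmetric}
$\displaystyle\sum_{s,t}\bigl(\sqrt{m(s,t)}-\sqrt{m(t,s)}\bigr)^2\le1$.
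\end{lemma}

\begin{proof}
We have $m(s,t)=\|\iota(p_s)\iota(\chi)\alpha(p_t)\|^2$, while Lemma~\ref{lem:markov}(1) gives $m(t,s)=\|\iota(p_s)\alpha(\chi)\alpha(p_t)\|^2$. So the sum is at most $\sum\|\iota(p_s)\,\nabla\chi\,\alpha(p_t)\|^2=\|\nabla\chi\|^2$.
\end{proof}

\begin{lemma}\label{lem:variance}
$\kappa(s)\le8(s+1)\,\nu(s)$.
\end{lemma}

\begin{proof}
Let $x=\chi p_s$, and write $\nabla\Psi=\nabla L^*\,\alpha(L)+\iota(L)^*\,\nabla L$. By \eqref{eq:lipschitz}, $\alpha(L)$ has norm at most $\sqrt s+2$ on each isotypic component where $\iota(x)$ is nonzero. Hence
$$\|\iota(x)\,\nabla L^*\,\alpha(L)\|\le(\sqrt s+2)\sqrt{\nu(s)}.$$
Naturality gives $(1\ot x)L=Lx$, so $\|\iota(x)\iota(L)^*\,\nabla L\|\le\sqrt s\,\|\iota(1\ot x)\nabla L\|$. We expand the square of the last norm, using $PL=L$ and then parts (1) and (3) of Lemma~\ref{lem:markov}:
\begin{align*}
\|\iota(1\ot x)\nabla L\|^2&=\Tr\bigl((1\ot x^2)\,P(LL^*)\bigr)-\Tr(x^2\Psi)\\
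&=\Tr\bigl(L^*(1\ot P(x^2))L\bigr)-\Tr(x^2\Psi)\\
&=\Tr\bigl(\Psi\,P(x^2)\bigr)-\Tr(x^2\Psi)=\nu(s).
\end{align*}
Thus $\kappa(s)\le(2\sqrt s+2)^2\nu(s)$.
\end{proof}

\subsection{Two inequalities}
Let $r\ge100$. Let $\zeta$ be the continuous function which is $1$ on $[0,2r]$, is $0$ on $[3r,\infty)$, and is linear in between. When $|\sqrt s-\sqrt t|\le2$, we have
\begin{equation}\label{eq:neighbours}
s\le r\ \Longrightarrow\ t\le2r,\qquad\qquad s>4r\ \Longrightarrow\ t>3r.
\end{equation}
The first inequality is a summation by parts.

\begin{lemma}\label{lem:parts}
$\displaystyle N(r)\le\frac{K(4r)-K(r)}{2r}+K(4r)^{1/2}$.
\end{lemma}

\begin{proof}
Let $g(s,t)=\int_s^t\zeta$. On the support of $m$, Taylor's formula and \eqref{eq:neighbours} give
$$g(s,t)\ge\zeta(s)(t-s)-\frac{(t-s)^2}{2r}\,1_{r<s\le4r},\qquad|g(s,t)|\le|t-s|\,1_{s\le4r}.$$
Since $\nu\ge0$, the first bound yields $\sum gm\ge N(r)-(K(4r)-K(r))/2r$. Since $g$ is antisymmetric, Lemma~\ref{lem:symmetric} and Cauchy--Schwarz yield
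$$\sum gm=\frac12\sum_{s,t}g(s,t)\bigl(m(s,t)-m(t,s)\bigr)\le\Bigl(\sum g^2m\Bigr)^{1/2}\le K(4r)^{1/2}.\qedhere$$
\end{proof}

The second comes from applying the Hardy inequality to a truncation of $L$.

\begin{lemma}\label{lem:key}
$K(r)\le c\Lambda\,(N(4r)+r)$.
\end{lemma}

\begin{proof}
Put $z=\zeta(\Psi)$ and $\theta=\chi z$. We first bound $\En(L\theta)$. From $\nabla\theta=\nabla\chi\,\alpha(z)+\iota(\chi)\nabla z$ and Lemma~\ref{lem:variance} we get
$$\|\nabla\theta\|^2\le2+2\sum_{s,t}(\zeta(t)-\zeta(s))^2m(s,t)\le2+\frac{2K(4r)}{r^2}\le2+\frac{cN(4r)}{r}.$$
Now $\nabla(L\theta)=\nabla L\,\iota(\theta)+\alpha(L)\nabla\theta$. The first term has squared norm at most $N(3r)$. By \eqref{eq:neighbours} the range of $\nabla\theta$ lies in that of $\alpha(p_{\le4r})$, so the second has squared norm at most $4r\|\nabla\theta\|^2$. Also $\eps\|L\theta\|^2\le3r$. Therefore
\begin{equation}\label{eq:energy}
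\En(L\theta)\le c\,(N(4r)+r).
\end{equation}
By Lemma~\ref{lem:markov}(3), $\tilde L=e_M^*L$ satisfies $\En(\tilde L\theta)=\En(L\theta)$.

Next, compute $\Psi_{M\ot S}=e_S\Psi_{S\ot M}e_S^*$ in two ways by \eqref{eq:t}. This gives $\nabla\Psi=y_1-y_2$, where
$$y_1=t_{M,S}+t_{M,S}^*,\qquad y_2=e_S\,(t_{S,M}+t_{S,M}^*)\,e_S^*.$$
By naturality, $t_{M,S}$ commutes with $\theta\ot1$ and $t_{S,M}$ commutes with $1\ot\theta$. Using \eqref{eq:dual} in the second line, we obtain
\begin{align*}
\|\iota(\theta)y_1\|^2&\le4\|t_{M,S}^*(\theta\ot1)\|^2=4\Tr\bigl(\theta\tilde L^*(1\ot\beta)\tilde L\theta\bigr),\\
\|\alpha(\theta)y_2\|^2&\le4\|t_{S,M}(1\ot\theta)\|^2=4\Tr\bigl(\theta L^*(\beta\ot1)L\theta\bigr).
\end{align*}
By Lemma~\ref{lem:hardy}, both are at most $8\Lambda\,\En(L\theta)$.

Finally, \eqref{eq:neighbours} gives $\iota(p_{\le r})=\iota(p_{\le r})\alpha(z)$, and so
$$\iota(\chi p_{\le r})\nabla\Psi=\iota(p_{\le r})\bigl(\iota(\theta)y_1-\alpha(\theta)y_2+\nabla\chi\,\alpha(z)y_2\bigr).$$
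The left side has squared norm $K(r)$. On the right, $\|\nabla\chi\|\le1$ and $\|\alpha(z)y_2\|_\infty\le2\sqrt{3r}$. The lemma now follows from \eqref{eq:energy} and $\Lambda\ge1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:estimate}}
Lemmas~\ref{lem:parts} and~\ref{lem:key} give
$$N(r)\le\frac{K(4r)}{r}+r\le\frac{c\Lambda}{r}\bigl(N(16r)+4r\bigr)+r.$$
So there is an absolute constant $c_0\ge100$ such that $N(r)\le N(16r)/32+2r$ whenever $r\ge c_0\Lambda$. Since $N$ is bounded, iteration gives $N(r)\le4r$ for these $r$. In particular,
\begin{equation}\label{eq:apriori}
N(r)\le4c_0\Lambda\qquad\text{for all }r\le c_0\Lambda.
\end{equation}

Let $N_k$ be the function attached to $\chi_k$, and put $n(r)=\lim_\omega N_k(r)/\Lambda(\eps_k)$. By Theorem~\ref{thm:recurrence} we have $\Lambda(\eps_k)\to\infty$, so \eqref{eq:apriori} shows that $n(r)\le4c_0$ for every $r$. On the other hand, for $r\ge100$, Lemmas~\ref{lem:variance} and~\ref{lem:parts} give
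$$N_k(r)\le17\bigl(N_k(4r)-N_k(r)\bigr)+\bigl(8(4r+1)N_k(4r)\bigr)^{1/2}.$$
After division by $\Lambda(\eps_k)$ the last term tends to zero. Hence $n(4r)\ge\frac{18}{17}\,n(r)$. A bounded, nonnegative, increasing function with this property is zero. \qed

\section{Final reductions}\label{sec:final}

\subsection{A symmetric central object}
We need to work with subspaces which are not closed. Let $V$ be central and let $T,Y,Z\in\Cat$. A morphism $T\to Y\ot V\ot Z$ is a finite sum $\sum(1\ot v_i\ot1)f_i$, where the $f_i$ run over bases of the spaces $\Hom(T,Y\ot U\ot Z)$ with $U$ simple, and $v_i\in V(U)$. We call the $v_i$ its \emph{coefficients}. They are recovered by composing with morphisms of $\Cat$ and taking partial traces.

A family $V_0$ of linear subspaces $V_0(U)\subset V(U)$ is \emph{stable} if the coefficients of $e_Y(1\ot v)$ lie in $V_0$ whenever $v$ does. A linear map $\pi$ from $V_0$ to a central object is \emph{equivariant} if applying it to coefficients takes $e_Y(1\ot v)$ to $e_Y(1\ot\pi v)$. It is enough to check these conditions for $Y=S$. By bending the strand $Y$, they imply the same conditions for $e_Y^*(v\ot1)$. The closure of a stable subspace is thus a central object.

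For $v\in V(U)$ and $w\in W(U')$, naturality gives
\begin{equation}\label{eq:J}
J_{V,W}(v\ot w)=(1\ot v)\,e^W_U(1\ot w)-(w\ot1)\,(e^V_{U'})^*(v\ot1).
\end{equation}
So $J$ and $J^*$ commute with equivariant maps in either variable, even unbounded ones.

\begin{theorem}\label{thm:symmetric}
There is a nonzero harmonic cocycle with values in a central object $W$ such that $J_{W,W}=0$.
\end{theorem}

\begin{proof}
Choose $\eps_k\to0$ and positive $\chi_k$ with $\En_{\eps_k}(\chi_k)\le1$ and $\Tr(\beta\chi_k^2)\ge\Lambda(\eps_k)/2$. Put $a_k=\Lambda(\eps_k)^{-1/2}\chi_k$. By Theorems~\ref{thm:recurrence} and~\ref{thm:estimate}, for every $r$,
\begin{equation}\label{eq:three}
\tfrac12\le\|\iota(a_k)b\|^2\le1,\qquad\|\nabla a_k\|\to0,\qquad\lim_\omega\|\iota(a_kp_{\le r})\nabla L^*\|=0.
\end{equation}
Let $M_0\subset M$ be the smallest stable subspace containing the coefficients of $b$. For any $v\in M(U)$ we have
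$$\iota(a_k)\,e_S(1\ot v)=e_S(1\ot a_kv)-\nabla a_k\;e_S(1\ot v),$$
and the last term tends to zero. So the vectors $v$ with $\sup_k\|a_kv\|<\infty$ form a stable subspace. It contains $M_0$ by \eqref{eq:three}, and $\pi(v)=(a_kv)_k$ is an equivariant map $M_0\to M^\omega$. Let $W$ be the closure of its image. By \eqref{eq:cocycle} the coefficients of every $b_Y$ lie in $M_0$. Applying $\pi$ to them gives a harmonic cocycle with values in $W$, which is nonzero by \eqref{eq:three}.

Let $u\in M(U)$ and $v\in M_0(U')$. By Lemma~\ref{lem:gradient},
$$\nabla L^*(u\ot v\ot1_S)=(1\ot b^*)\bigl(J_{M,M}^*(u\ot v)\ot1_S\bigr).$$
This is a morphism $U\ot U'\ot S\to M\ot S$, with coefficients in $M_0$ by \eqref{eq:J}. Its range lies in that of $\iota(p_{\le r})$ for some $r$. The last part of \eqref{eq:three} therefore shows that $\pi$ kills its coefficients. In other words,
$$(1_W\ot b^*)\bigl(J_{W,M}^*(u\ot\pi v)\ot1_S\bigr)=0.$$
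The vectors $\pi v$ are dense in $W$. Taking adjoints, we conclude that $(J_{W,M}\ot1)(1_W\ot b)=0$.

Thus every coefficient $u$ of $b$ satisfies $J_{W,M}(1_W\ot u)=0$. The vectors with this property form a stable subspace, since
$$(J_{W,M}\ot1)\bigl(1_W\ot e^M_Y(1\ot u)\bigr)(e^W_Y\ot1)=e^{M\ot W}_Y\bigl(1_Y\ot J_{W,M}(1_W\ot u)\bigr).$$
Hence $J_{W,M}(w\ot u)=0$ for all $w$ in $W$ and $u$ in $M_0$. Applying $\pi$ in the second variable gives $J_{W,W}(w\ot\pi u)=0$, and so $J_{W,W}=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $W$ be as in Theorem~\ref{thm:symmetric}, and call its cocycle $b'$. Let $\RR$ be the full rigid tensor subcategory of $A$-$A$ bimodules generated by the simple $A$-$A$ summands of $W$.

The two crossings of $W$ with itself agree. By rotating and composing crossings, the same is true for any two objects $V$ and $V'$ which are direct sums of tensor products of $W$ and $\bar W$. Now $e^{V'}_V$ is natural with respect to all morphisms of ind-objects in $V$, while $(e^V_{V'})^*$ is natural with respect to all morphisms of ind-objects in $V'$. These unitaries are equal, so they are natural in both variables. For $U,U'\in\RR$, choose isometries $v\colon U\to V$ and $v'\colon U'\to V'$. Then
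$$(v'\ot v)^*\,e^{V'}_V\,(v\ot v')\colon U\ot U'\to U'\ot U$$
is unitary and independent of the choices, and these maps form a symmetric braiding on $\RR$. The Doplicher--Roberts theorem \cite{DR} says that a rigid $C^*$-tensor category with simple unit and a unitary symmetric braiding is equivalent, as a $C^*$-tensor category, to $\Rep(G)$ for a compact group $G$. So $\RR\simeq\Rep(G)$.

Let $C\subset B$ be the sum of those isotypic components of ${}_AB_A=X\ot\bar X$ which lie in $\RR$. Since $\RR$ is closed under tensor products and duals, $C$ is closed under products and adjoints. It is therefore an intermediate subfactor. The category generated by ${}_AC_A$ is a full rigid tensor subcategory of $\Rep(G)$, hence the representation category of a quotient of $G$. So $A<C$ is classical.

It remains to see that $C\ne A$. Since $b'$ is nonzero, \eqref{eq:cocycle} and \eqref{eq:dual} show that $b'_X\ne0$. By Frobenius reciprocity, $b'_X$ gives a nonzero morphism $X\ot\bar X\to W$. Its restriction to the summand ${}_AA_A$ is a multiple of the partial trace of $b'_X$, which vanishes because $b'$ is harmonic. So some other simple summand of $X\ot\bar X$ occurs in $W$, and this summand lies in $C$. \qed

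\begin{thebibliography}{99}

\bibitem{ArY} H.~Araki and S.~Yamagami. An inequality for Hilbert--Schmidt norm. \emph{Comm. Math. Phys.} 81 (1981).

\bibitem{AY} M.~Asaeda and S.~Yasuda. On Haagerup's list of potential principal graphs of subfactors. \emph{Comm. Math. Phys.} 286 (2009).

\bibitem{BV} T.~Banica and R.~Vergnioux. Growth estimates for discrete quantum groups. \emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 12 (2009).

\bibitem{BDKY} I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin. Disorder, entropy and harmonic functions. \emph{Ann. Probab.} 43 (2015).

\bibitem{BH} D.~Bisch and U.~Haagerup. Composition of subfactors: new examples of infinite depth subfactors. \emph{Ann. Sci. \'Ecole Norm. Sup.} 29 (1996).

\bibitem{CMS} F.~Calegari, K.~Morrison, and N.~Snyder. Cyclotomic integers, fusion categories, and subfactors. With an appendix by V.~Ostrik. arXiv:1004.0665.

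\bibitem{DPR} A.~D'Andrea, C.~Pinzari, and S.~Rossi. Polynomial growth of discrete quantum groups, topological dimension of the dual and $*$-regularity of the Fourier algebra. \emph{Ann. Inst. Fourier} 67 (2017).

\bibitem{DR} S.~Doplicher and J.~E. Roberts. A new duality theory for compact groups. \emph{Invent. Math.} 98 (1989).

\bibitem{EK} A.~Erschler and A.~Karlsson. Homomorphisms to $\mathbf R$ constructed from random walks. \emph{Ann. Inst. Fourier} 60 (2010).

\bibitem{ENO} P.~Etingof, D.~Nikshych, and V.~Ostrik. On fusion categories. \emph{Ann. of Math.} 162 (2005).

\bibitem{Gr} R.~I. Grigorchuk. Degrees of growth of finitely generated groups, and the theory of invariant means. \emph{Math. USSR-Izv.} 25 (1985).

\bibitem{HI} F.~Hiai and M.~Izumi. Amenability and strong amenability for fusion algebras with applications to subfactor theory. \emph{Internat. J. Math.} 9 (1998).

\bibitem{KV} V.~A. Kaimanovich and A.~M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11 (1983).

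\bibitem{Kl} B.~Kleiner. A new proof of Gromov's theorem on groups of polynomial growth. \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{KS} N.~Korevaar and R.~Schoen. Global existence theorems for harmonic maps to non-locally compact spaces. \emph{Comm. Anal. Geom.} 5 (1997).

\bibitem{KRVV} D.~Kyed, S.~Raum, S.~Vaes, and M.~Valvekens. $L^2$-Betti numbers of rigid $C^*$-tensor categories and discrete quantum groups. \emph{Anal. PDE} 10 (2017). arXiv:1701.06447.

\bibitem{Mok} N.~Mok. Harmonic forms with values in locally constant Hilbert bundles. \emph{J. Fourier Anal. Appl.}, special issue (1995).

\bibitem{NY} S.~Neshveyev and M.~Yamashita. Drinfeld center and representation theory for monoidal categories. \emph{Comm. Math. Phys.} 345 (2016). arXiv:1501.07390.

\bibitem{Oz} N.~Ozawa. A functional analysis proof of Gromov's polynomial growth theorem. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 51 (2018).

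\bibitem{Po94} S.~Popa. Classification of amenable subfactors of type II. \emph{Acta Math.} 172 (1994).

\bibitem{Po95} S.~Popa. An axiomatization of the lattice of higher relative commutants of a subfactor. \emph{Invent. Math.} 120 (1995).

\bibitem{PSV} S.~Popa, D.~Shlyakhtenko, and S.~Vaes. Cohomology and $L^2$-Betti numbers for subfactors and quasi-regular inclusions. \emph{Int. Math. Res. Not.} (2018). arXiv:1511.07329.

\bibitem{Sh} Y.~Shalom. Rigidity of commensurators and irreducible lattices. \emph{Invent. Math.} 141 (2000).

\bibitem{WW} J.~Wan and J.~Wu. A half-line of indices of irreducible subfactors of the hyperfinite $\mathrm{II}_1$ factor. arXiv:2612.20589.

\bibitem{Wa} A.~Wassermann. Coactions and Yang--Baxter equations for ergodic actions and subfactors. In \emph{Operator algebras and applications, Vol.~2}, London Math. Soc. Lecture Note Ser. 136 (1988).

\end{thebibliography}

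\end{document}
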